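\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\gh{\hat{\mathfrak g}}
\def\hh{\hat{\mathfrak h}}
\def\bh{\hat{\mathfrak b}}
\def\fl{{\mathfrak l}}
\def\fu{{\mathfrak u}}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cT{{\mathcal T}}
\def\al{\alpha}
\def\la{\lambda}
\def\ep{\epsilon}
\def\ad{{\rm ad}\,}
\def\wt{{\rm wt}\,}
\def\Adm{{\rm Pr}}
\def\cox{{\sf h}}
\def\pf{\noindent {\bf Proof: \,}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{center}
{\Large {\bf Admissible levels and rationality of\\[4pt] affine vertex operator algebras}}
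\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
This paper determines the levels $k$ at which the simple affine vertex
operator algebra $L_k(\g)$ of a finite dimensional simple Lie algebra $\g$
is rational in the category $\cO$. Adamovi\'c and Milas conjectured, and
Arakawa proved, that every admissible level has this property. The
converse is established here: at any other level the vacuum module has a
nonsplit extension among the $L_k(\g)$-modules in $\cO$. As an
application, all pairs $(k,g)$ such that $g$ is an inner automorphism of
finite order and $L_k(\g)$ is $g$-rational are classified.
\end{abstract}

\section{Introduction}

This paper is about complete reducibility of modules for the simple affine
vertex operator algebras $L_k(\g)$. The main result is that the admissible
levels of Kac and Wakimoto are exactly the levels at which the
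$L_k(\g)$-modules in the category $\cO$ are completely reducible.

If $k$ is a nonnegative integer then $L_k(\g)$ is rational \cite{FZ}. A
larger set of levels, called admissible, was singled out in
\cite{KW1}-\cite{KW2} in the study of modular invariant characters. At a
nonintegral admissible level $L_k(\g)$ is not rational. Adamovi\'c and
Milas \cite{AM} conjectured that it is nevertheless {\em rational in the
category $\cO$}. That is, its modules in $\cO$ are completely reducible and
only finitely many of them are irreducible. The conjecture was proved for
${\mathfrak{sl}}_2$ in \cite{AM} and \cite{DLM1}, and for every $\g$ by
Arakawa \cite{A}.

It is natural to ask whether there are other levels with this property. Two
closely related properties do hold at some nonadmissible levels. The
algebra $L_{-2}(D_4)$ and its analogues of type $E$ have only finitely many
irreducible modules in $\cO$ (see \cite{P} and \cite{ArM}), and the ordinary
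$L_k(\g)$-modules are completely reducible at many nonadmissible levels
\cite{AKMPP}. Gorelik and Kac \cite{GK} studied extensions between
irreducible highest weight modules of the affine Lie algebra itself, and a
conjectural description of the irreducible $L_k(\g)$-modules for simply
laced $\g$ is discussed in \cite{SYZ}. We do not know of an earlier answer
to the question which covers all $\g$ and $k$. The difficulty is that the
maximal ideal of the universal affine vertex algebra is not explicit in
general, so it is hard to tell whether a given extension is an
$L_k(\g)$-module.

We prove that there are no other levels (Theorem \ref{main1}). In fact, if
$k$ is not admissible then complete reducibility already fails at the
vacuum module. In particular, the finiteness condition in the definition of
rationality in $\cO$ follows from complete reducibility.

We then turn to twisted modules in the sense of \cite{DLM2}. For a simple,
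finitely strongly generated vertex operator algebra of CFT type,
rationality implies $C_2$-cofiniteness \cite{DGRZ}; see also \cite{SY} for
algebras generated in weight one. Twisted rationality is less restrictive.
Let $g$ be an inner automorphism of $\g$ of finite order. We show in
Theorem \ref{main2} that $L_k(\g)$ is $g$-rational if and only if $k$ is
admissible and one of the following holds: $k$ is an integer, or $\g^g$ is
abelian, or the denominator of $k$ is the lacing number of $\g$ and all
roots of $\g^g$ are short. The sufficiency in the first case is in
\cite{L}. In the second case it is close to the results of \cite{DLM1} and
\cite{Lin} on $\Q$-graded vertex operator algebras.

Our approach avoids the maximal ideal altogether. We make new
$L_k(\g)$-modules from the vacuum module by inverting a Chevalley generator
$f$ and twisting by a complex power of $f$. These tools are classical.
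Complex powers of $f$ appear in \cite{MFF}, twisted localization is due to
Mathieu \cite{M}, and the functors of Section 4 are a form of those of
Enright \cite{E} and Arkhipov \cite{Ark}. Functors of this kind were applied
to affine vertex algebras in \cite{A} and \cite{FK}.

For rational $k$, admissibility means that one integer
$m=\langle k\Lambda_0+\rho,\beta^\vee\rangle$ is positive, where $\beta$ is
a certain real root. We first move $\beta$ to a simple root by equivalences
of categories of $L_k(\g)$-modules. If $m<0$, the extension we need is
generated by $f^mv$, where $v$ is a highest weight vector. If $m=0$ the
weight $k\Lambda_0$ is dominant and this gives nothing. In that case we use
the vector $f^{\ep}v$ with $\ep^2=0$. It produces either the desired
extension or a self-extension which cannot exist. Since we need the
functors on modules where the Cartan subalgebra is not diagonalizable, we
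construct them in full.

\section{The affine vertex operator algebra $L_k(\g)$}

Let $\g$ be a complex simple Lie algebra of rank $l$ with Cartan subalgebra
$\h$, highest root $\theta$ and highest short root $\theta_s$. The
invariant form is normalized by $(\theta,\theta)=2$. We write $\cox$,
$\cox^\vee$ and $r\in\{1,2,3\}$ for the Coxeter number, the dual Coxeter
number and the lacing number. If $r=1$ all roots are regarded as long. Let
$\Z_+$ be the set of nonnegative integers.

We follow \cite{K} for the affine Lie algebra
$$\gh=\gh'\oplus\C D,\qquad \gh'=\g\otimes\C[t,t^{-1}]\oplus\C K.$$
Set $u(n)=u\otimes t^n$, so that $[D,u(n)]=nu(n)$. Let
$\hh'=\h\oplus\C K$ and $\hh=\hh'\oplus\C D$. The simple roots are
$\al_0=\delta-\theta,\al_1,\dots,\al_l$, the Chevalley generators are
$e_i,f_i$, and $\bh$ is the subalgebra generated by $\hh$ and the $e_i$.
Denote by $Q$ the root lattice of $\gh$, by $\Delta$ the set of real roots
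and by $\Delta_+$ the set of positive real roots. Fix $\rho\in\hh^*$ with
$\langle\rho,\al_i^\vee\rangle=1$ for all $i$ and put
$w\circ\la=w(\la+\rho)-\rho$. Let $\hat W$ be the Weyl group of $\gh$ and
$\widetilde W$ the extended Weyl group, which contains the translations by
all coweights of $\g$. Then $\widetilde W$ is transitive on the real roots
of a given length. Each of its elements has the form $w\pi$, where
$w\in\hat W$ and $\pi$ permutes the simple roots.

Let $L(\la)$ be the irreducible $\gh$-module with highest weight $\la$. For
$k\in\C$ let $V^k(\g)$ be the universal affine vertex algebra and $N_k$ its
maximal proper graded ideal. Then
$$L_k(\g)=V^k(\g)/N_k\cong L(k\Lambda_0)$$
is a simple vertex algebra, and a vertex operator algebra if
$k\ne-\cox^\vee$. The weak $V^k(\g)$-modules are the $\gh'$-modules of
level $k$ which are {\em restricted}, that is, $u(n)w=0$ for $n\gg0$
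\cite{FZ}, \cite{LL}. Such a module is a weak $L_k(\g)$-module if and only
if $Y(a,z)=\sum_na_nz^{-n-1}$ vanishes on it for all $a\in N_k$.

\begin{definition}
A {\em weight module} is a $\gh$-module on which $\hh$ is diagonalizable.
The category $\cO$ consists of the weight modules with finite dimensional
weight spaces whose weights lie in a finite union of sets
$\la-\sum_i\Z_+\al_i$. We denote by $\cO_k$ the full subcategory of those
objects which are weak $L_k(\g)$-modules.
\end{definition}

\begin{remark}\label{rD}
The operator $D$ does not affect the splitting of extensions. Let
$L\subset E$ be weight modules and $\pi:E\to L$ a $\gh'$-linear retraction.
Sending $w\in E_\mu$ to the component of $\pi(w)$ in $L_\mu$ defines a
$\gh$-linear retraction.
\end{remark}

For $\la\in\hh^*$ set
$$\Delta(\la)=\{\gamma\in\Delta\mid
\langle\la+\rho,\gamma^\vee\rangle\in\Z\},\qquad
\Delta(\la)_+=\Delta(\la)\cap\Delta_+.$$
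Let $\Pi(\la)$ be the set of $\beta\in\Delta(\la)_+$ such that the
reflection $s_\beta$ permutes $\Delta(\la)_+\setminus\{\beta\}$. These are
the simple roots of $\Delta(\la)$, and every element of $\Delta(\la)_+$ is
a sum of them \cite{KT}. We call $\la$ {\em regular dominant} if
$\langle\la+\rho,\gamma^\vee\rangle>0$ for all $\gamma\in\Delta(\la)_+$.

Suppose that $k+\cox^\vee=p/q$ with coprime integers $p,q$ and $q>0$. For a
root $\al$ of $\g$ we have
\begin{equation}\label{eint}
\al+n\delta\in\Delta(k\Lambda_0)\iff
\begin{cases} q\mid n &\text{if $\al$ is long,}\\
q\mid rn &\text{if $\al$ is short.}\end{cases}
\end{equation}
Hence $\Pi(k\Lambda_0)=\{\beta_k,\al_1,\dots,\al_l\}$ (cf. \cite{KW3}),
where $\beta_k$ and $m_k=\langle k\Lambda_0+\rho,\beta_k^\vee\rangle$ are
given by
\begin{equation}\label{ebeta}
\begin{array}{lll}
\beta_k=q\delta-\theta,& m_k=p-\cox^\vee+1&\text{if }\gcd(q,r)=1,\\[2pt]
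\beta_k=\frac{q}{r}\delta-\theta_s,\quad& m_k=p-\cox+1\quad&\text{otherwise.}
\end{array}
\end{equation}

\begin{definition}
The level $k$ is {\em admissible} if $k\in\Q$ and $m_k>0$. In this case
$\Adm_k$ is the set of regular dominant weights $\la$ of level $k$ such
that $\Delta(\la)=y\Delta(k\Lambda_0)$ for some $y\in\widetilde W$.
\end{definition}

The first part of the next theorem is in \cite{KW2}-\cite{KW3}. The other
two parts are the main theorem of \cite{A}.

\begin{theorem}\label{known}
Let $k$ be admissible. Then

(1) $\Adm_k$ is finite modulo $\C\delta$.

(2) $L(\la)$ belongs to $\cO_k$ if and only if $\la\in\Adm_k$.

(3) Every module in $\cO_k$ is completely reducible.
\end{theorem}

We also need a larger category. For any $k\in\C$ let $\cE_k$ be the
category of $\gh$-modules which are weak $L_k(\g)$-modules and on which
$\bh$ acts locally finitely. It contains $\cO_k$ and is closed under taking
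submodules and quotients. By a {\em highest weight flag} we mean a finite
filtration whose quotients are highest weight modules.

\begin{lem}\label{lflag}
(1) A $\gh$-module generated by a finite dimensional $\bh$-submodule has a
highest weight flag.

(2) $\bh$ acts locally finitely on a $\gh$-module if and only if the module
is a sum of submodules with highest weight flags.

(3) A finitely generated weight module in $\cE_k$ belongs to $\cO_k$.
\end{lem}

\pf A finite dimensional $\bh$-module is the sum of its generalized weight
spaces, and the $e_i$ raise the weights. So it has a filtration with one
dimensional quotients on which the $e_i$ vanish. This gives (1). A module
with a highest weight flag is the sum of finite dimensional generalized
weight spaces, and its weights lie in finitely many sets
$\la-\sum_i\Z_+\al_i$. In particular only finitely many of its weights lie
above a given one. Together with (1) this gives (2) and (3). \qed

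\medskip
Suppose that $\hh$ acts locally finitely on a $\gh$-module $M$. For
$h\in\hh$ let $\nu_M(h)$ be the operator which equals $h-\mu(h)$ on the
generalized weight space of weight $\mu$. It is locally nilpotent, depends
linearly on $h$ and is compatible with homomorphisms. It commutes with
$\gh$ because $\ad h$ is diagonalizable. Clearly $M$ is a weight module if
and only if $\nu_M=0$.

\section{The modules $f^xM_f$}

In this section we fix a simple root $\al=\al_i$ and write $e=e_i$ and
$f=f_i$. Since $\ad f$ is locally nilpotent on $U=U(\gh)$, the powers of $f$
form an Ore set. Let $U_f$ be the localization. If $f$ acts injectively on
a $\gh$-module $M$, then $M$ is a submodule of $M_f=U_f\otimes_UM$, and each
vector of $M_f$ is carried into $M$ by a power of $f$. Thus $M_f$ is an
{\em essential extension} of $M$: every nonzero submodule of $M_f$ meets
$M$ nontrivially.

As in \cite{M}, define for $u\in U_f$ and an indeterminate $x$
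$$\Theta_x(u)=\sum_{j\ge0}\binom{x}{j}f^{-j}(-\ad f)^j(u)\in U_f[x].$$
For $n\in\Z_+$ we have $\Theta_n(u)=f^{-n}uf^n$. A polynomial identity which
holds on $\Z_+$ holds identically. Therefore $\Theta_x$ is an algebra
homomorphism, $\Theta_x\Theta_y=\Theta_{x+y}$, and the formula for
$\Theta_n$ is valid for all $n\in\Z$. From the definition,
\begin{equation}\label{etheta}
\begin{gathered}
\Theta_x(f)=f,\qquad \Theta_x(h)=h-x\al(h)\quad(h\in\hh),\\
\Theta_x(e)=e+xf^{-1}(\al^\vee+1-x),\qquad \Theta_x(e_j)=e_j\quad(j\ne i).
\end{gathered}
\end{equation}

Now let $f$ act injectively on $M$ and let $x$ be any $\gh$-endomorphism of
$M$, for example a scalar. Then $x$ extends to $M_f$. We let $f^xM_f$ be a
copy of the vector space $M_f$, with elements written $f^xw$, and with the
action
$$u\cdot f^xw=f^x\,\Theta_x(u)w\qquad(u\in U_f,\ w\in M_f).$$
For $j\in\Z$ we abbreviate $f^x(f^jw)$ to $f^{x+j}w$. Then
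\begin{equation}\label{eshift}
u\cdot f^{x+j}w=f^{x+j}\,\Theta_{x+j}(u)w.
\end{equation}

\begin{prop}\label{ploc}
If $M$ is a weak $L_k(\g)$-module, then so is $f^xM_f$. In particular so is
$M_f$.
\end{prop}

\pf Let $y$ be an indeterminate. Apply the construction to the module
$M[y]$ and to multiplication by $y$. We get a module $P$ whose elements are
$f^y\phi(y)$ with $\phi\in M_f[y]$. Substituting $x$ for $y$ maps $P$ onto
$f^xM_f$, so it is enough to treat $P$.

By (\ref{etheta}), $K$ acts on $P$ as $k$. Let $u\in\g$ and $n\geq4$. Then
$(\ad f)^ju(n)$ vanishes for $j\ge4$ and lies in
$\g\otimes t^{n-3}\C[t]$ for $j\le3$. It follows from (\ref{eshift}) that,
for fixed $w\in M$ and $j\in\Z$, we have $u(n)f^{y+j}w=0$ when $n$ is large.
So $P$ is restricted and is a weak $V^k(\g)$-module.

Take $a\in N_k$, $n\in\Z$ and $w\in M_f$, and write
$a_n(f^yw)=f^y\phi(y)$. For each integer $s$ the map
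$$P\to M_f,\qquad f^y\psi(y)\mapsto f^s\psi(s)$$
is a surjective $\gh$-homomorphism. Hence $M_f$ is restricted and the map
commutes with $a_n$. Thus $f^s\phi(s)=a_n(f^sw)$. If $s$ is large then
$f^sw\in M$ and the right hand side is zero. So the polynomial $\phi$ has
infinitely many zeros and $\phi=0$. Since $a_n$ commutes with $y$, it
vanishes on $P$. \qed

\begin{lem}\label{linj}
If $\langle\la+\rho,\al^\vee\rangle$ is a positive integer then $f$ is
locally nilpotent on $L(\la)$. Otherwise $f$ is injective on $L(\la)$.
\end{lem}

\pf The vectors killed by a power of $f$ form a submodule. It contains the
highest weight vector exactly when $\langle\la,\al^\vee\rangle\in\Z_+$.
\qed

\section{Reflection functors}

We now use the modules $f^xM_f$ to compare different parts of $\cE_k$. For
$\la\in\hh^*$ of level $k$, let $\cE_k[\la]$ consist of the modules in
$\cE_k$ whose generalized weights lie in $\la+Q$.

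\begin{prop}\label{prefl}
Let $\al$ be a simple root which is not in $\Delta(\la)$. Then there is a
linear equivalence $\cT:\cE_k[\la]\to\cE_k[s_\al\circ\la]$ such that
$$\cT(L(\mu))\cong L(s_\al\circ\mu),\qquad
\nu_{\cT(M)}(s_\al h)=\cT(\nu_M(h))$$
for all $L(\mu)$ and $M$ in $\cE_k[\la]$ and all $h\in\hh$.
\end{prop}

\pf Let $e,f$ be as in Section 3. For $c\in\C\setminus\Z$ let
${\mathcal C}_c$ be the category of all $\gh$-modules on which $\hh$ is
locally finite, $e$ is locally nilpotent and the eigenvalues of $\al^\vee$
lie in $c+\Z$. We first construct an equivalence
$\cT_c:{\mathcal C}_c\to{\mathcal C}_{-c}$.

Let $M\in{\mathcal C}_c$ and let $M^e$ be the kernel of $e$. For $w\in M^e$,
\begin{equation}\label{esl2}
ef^jw=jf^{j-1}(\al^\vee+1-j)w.
\end{equation}
The operators $\al^\vee+1-j$ are invertible on $M^e$, and hence so is
$e^jf^j$ for $j\geq0$. If $w\in M$ and $e^{j+1}w=0$, we can therefore find
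$w'\in M^e$ with $e^j(w-f^jw')=0$. It follows that $f$ is injective and
$$M=\bigoplus_{j\ge0}f^jM^e,\qquad M_f=\bigoplus_{j\in\Z}f^jM^e.$$
Formula (\ref{esl2}) holds in $M_f$ for all $j\in\Z$. It shows that $M$ is
exactly the set of vectors in $M_f$ which are killed by a power of $e$.

Put $x=c+\nu_M(\al^\vee)$, and let $\cT_c(M)$ be the set of vectors in
$f^xM_f$ which are killed by a power of $e$. This is a submodule since
$\ad e$ is locally nilpotent, and it is functorial in $M$. We have
$M^e=\bigoplus_{m\in\Z}M^e_m$, where $\al^\vee+1=x+m$ on $M^e_m$. By
(\ref{etheta}) and (\ref{eshift}),
$$e\cdot f^{x+j}w=(m-j)f^{x+j-1}(x+j)w\qquad(w\in M^e_m).$$
As $x+j$ is invertible, we obtain
$$\cT_c(M)=\bigoplus_{m\in\Z}\ \bigoplus_{j\ge m}f^{x+j}M^e_m,\qquad
\cT_c(M)_f=f^xM_f.$$
The element $h\in\hh$ acts on $f^xM_f$ through $h-x\al(h)$. The nilpotent
part of this operator is $\nu_M(h)-\al(h)\nu_M(\al^\vee)=\nu_M(s_\al h)$.
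This proves the formula for $\nu$. Taking $h=\al^\vee$, we see that
$\cT_c(M)\in{\mathcal C}_{-c}$ and that the exponent used to define
$\cT_{-c}$ on $\cT_c(M)$ is $-x$. So $\cT_{-c}\cT_c(M)$ is the set of
vectors killed by a power of $e$ in $f^{-x}f^xM_f=M_f$, which is $M$. By
symmetry $\cT_c$ and $\cT_{-c}$ are inverse equivalences.

Next suppose that $M$ is generated by a highest weight vector $v$ of weight
$\mu$. Then $x=c$ and $v\in M^e_m$, where
$c+m=\langle\mu+\rho,\al^\vee\rangle$. By (\ref{etheta}), $v'=f^{c+m}v$ is a
highest weight vector of weight $s_\al\circ\mu$. Let $M'$ be the submodule
of $\cT_c(M)$ generated by $v'$. Then $\cT_{-c}(M')=M\cap f^{-c}M'_f$
contains $v$ and so equals $M$. Hence $M'=\cT_c(M)$. Thus $\cT_c$ takes
highest weight modules to highest weight modules, and $L(\mu)$ to
$L(s_\al\circ\mu)$.

An equivalence preserves exact sequences and sums of submodules. So by
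Lemma \ref{lflag} (2) and Proposition \ref{ploc}, both $\cT_c$ and
$\cT_{-c}$ take modules in $\cE_k$ to modules in $\cE_k$. Finally let
$c=\langle\la+\rho,\al^\vee\rangle$. Then $\cT_c$ changes the coset $\la+Q$
of generalized weights to $\la-c\al+Q=s_\al\circ\la+Q$, and its restriction
to $\cE_k[\la]$ is the required functor. \qed

\begin{prop}\label{pmove}
Let $\beta\in\Pi(\la)$. Then there are $w\in\hat W$ and a linear equivalence
$\cT_w:\cE_k[\la]\to\cE_k[w\circ\la]$ such that

(1) $w\beta$ is a simple root of $\gh$ and $w\Pi(\la)=\Pi(w\circ\la)$;

(2) $\cT_w(L(\mu))\cong L(w\circ\mu)$ and
$\nu_{\cT_w(M)}(wh)=\cT_w(\nu_M(h))$.

\noindent In particular $M$ is a weight module if and only if $\cT_w(M)$ is.
\end{prop}

\pf We use induction on the height of $\beta$. If $\beta$ is simple take
$w=1$. Otherwise choose a simple root $\al$ with $(\al,\beta)>0$, which is
possible as $(\beta,\beta)>0$. The root
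$s_\beta\al=\al-\langle\al,\beta^\vee\rangle\beta$ is negative, because
$\beta$ involves a simple root other than $\al$. By the definition of
$\Pi(\la)$ this forces $\al\notin\Delta(\la)$. Hence $s_\al$ maps
$\Delta(\la)_+$ onto $\Delta(s_\al\circ\la)_+$, and so it maps $\Pi(\la)$
onto $\Pi(s_\al\circ\la)$. The height of $s_\al\beta$ is smaller than that
of $\beta$. It remains to compose the functor of Proposition \ref{prefl}
with the one given by induction. \qed

\medskip
As a first consequence we get a restriction on self-extensions. Results of
this type were obtained in \cite{GK} from the Shapovalov determinant.

\begin{lem}\label{lself}
Let $0\to L(\la)\to N\to L(\la)\to0$ be an exact sequence in $\cE_k$. If
$\gamma\in\Pi(\la)$ and $\langle\la+\rho,\gamma^\vee\rangle>0$, then
$\nu_N(\gamma^\vee)=0$.
\end{lem}

\pf By Proposition \ref{pmove} we can assume that $\gamma=\al_i$ is simple.
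By Lemma \ref{linj}, $f_i$ is locally nilpotent on $L(\la)$ and hence on
$N$. Since $\bh$ acts locally finitely, $N$ is a sum of finite dimensional
modules for $\C e_i+\C\al_i^\vee+\C f_i$. Therefore $\al_i^\vee$ is
diagonalizable on $N$. \qed

\section{Rationality in the category $\cO$}

The next proposition supplies the extensions. It makes no assumption on the
level.

\begin{prop}\label{pext}
Let $L(\la)\in\cO_k$ and $\beta\in\Pi(\la)$, and put
$m=\langle\la+\rho,\beta^\vee\rangle$. Assume that one of the following
holds:

(a) $m<0$;

(b) $m=0$, and there is $\gamma\in\Pi(\la)$ with
$\langle\la+\rho,\gamma^\vee\rangle>0$ and $(\beta,\gamma)\ne0$.

\noindent Then $L(\la)$ has a proper essential extension in $\cO_k$ whose
weights lie in $\la+Q$.
\end{prop}

\pf It is enough to find a proper essential extension $E$ of $L(\la)$ which
is a weight module in $\cE_k[\la]$. Indeed, the submodule generated by a
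vector of $E$ outside $L(\la)$ then contains $L(\la)$ properly, and it lies
in $\cO_k$ by Lemma \ref{lflag} (3). Both the hypotheses and the existence
of such an $E$ are unchanged under the equivalence of Proposition
\ref{pmove}. So we can assume that $\beta=\al$ is a simple root.

Let $e,f$ be as in Section 3, let $L=L(\la)$ and let $v$ be its highest
weight vector. By Lemma \ref{linj} and Proposition \ref{ploc}, $L_f$ is a
weak $L_k(\g)$-module containing $L$. It is a weight module with weights in
$\la+Q$, and it is an essential extension of $L$. Our task is to find
$E\in\cE_k$ with $L\subsetneq E\subset L_f$.

We first assume (a). By (\ref{etheta}), the vector $f^mv\in L_f$ is killed
by every $e_j$, including $e$. So it generates a highest weight module
$E\in\cE_k$. This module contains $v=f^{-m}(f^mv)$ because $-m>0$. Its
highest weight $\la-m\al$ is not a weight of $L$. Thus $L\subsetneq E$.

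Now assume (b). Let $\C[\ep]$ be the algebra of dual numbers, so that
$\ep^2=0$. Apply the construction of Section 3 to the module
$L\otimes\C[\ep]$ and its endomorphism $\ep$. We get a weak
$L_k(\g)$-module $P=f^\ep(L\otimes\C[\ep])_f$ with
$$\ep P\cong L_f,\qquad P/\ep P\cong L_f.$$
Put $\tilde v=f^\ep v$. Since $(\al^\vee+1)v=0$, formula (\ref{etheta}) gives
$$e\tilde v=-\ep^2f^{\ep-1}v=0.$$
The other $e_j$ also kill $\tilde v$, and
\begin{equation}\label{edual}
h\tilde v=(\la(h)-\al(h)\ep)\tilde v\qquad(h\in\hh).
\end{equation}
So $\C\tilde v+\C\ep\tilde v$ is a two dimensional $\bh$-module. By Lemma
\ref{lflag} the submodule $N$ of $P$ which it generates belongs to $\cE_k$.
The image of $N$ in $P/\ep P$ is $L$. Identify $E=N\cap\ep P$ with a
submodule of $L_f$. Then $E\in\cE_k$, and $L\subset E$ as
$\ep\tilde v\in N$.

If $E=L$, we have an exact sequence $0\to L\to N\to L\to0$ in $\cE_k$. By
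(\ref{edual}),
$$\nu_N(\gamma^\vee)\tilde v=-\langle\al,\gamma^\vee\rangle\ep\tilde v\ne0.$$
This contradicts Lemma \ref{lself}. Hence $L\subsetneq E$. \qed

\begin{lem}\label{lvac}
If $k$ is not admissible, then $L(k\Lambda_0)$ has a proper essential
extension in $\cO_k$ whose weights lie in $k\Lambda_0+Q$.
\end{lem}

\pf Suppose first that $k\in\Q$. Then $m_k\le0$ in (\ref{ebeta}). If $m_k<0$
we apply Proposition \ref{pext} (a) with $\beta=\beta_k$. Let $m_k=0$. The
restriction of $\beta_k$ to $\h$ is a root of $\g$, so $(\beta_k,\al_j)\ne0$
for some $j$ with $1\le j\le l$. We have $\al_j\in\Pi(k\Lambda_0)$ and
$\langle k\Lambda_0+\rho,\al_j^\vee\rangle=1$. So Proposition \ref{pext} (b)
applies with $\gamma=\al_j$.

Now let $k\notin\Q$. We recall why $N_k=0$. Otherwise the lowest nonzero
homogeneous subspace of $N_k$, of degree $n>0$, contains a highest weight
vector for $\gh$. Its $\h$-weight $\mu$ is integral, and the Sugawara
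construction gives $2(k+\cox^\vee)n=(\mu,\mu+2\bar\rho)$, where $\bar\rho$
is the restriction of $\rho$ to $\h$. This would make $k$ rational. Thus
every module of level $k$ in $\cO$ belongs to $\cO_k$. The dual of the Verma
module with highest weight $k\Lambda_0$ is an essential extension of
$L(k\Lambda_0)$. It is proper because it has the weight $k\Lambda_0-\al_1$.
\qed

\medskip
We can now prove the first of our two main theorems.

\begin{theorem}\label{main1}
Let $\g$ be a finite dimensional complex simple Lie algebra and $k\in\C$.
The following are equivalent.

(1) $k$ is admissible.

(2) $L_k(\g)$ is rational in the category $\cO$. That is, every module in
$\cO_k$ is completely reducible, and $\cO_k$ has finitely many irreducible
modules up to $\gh'$-isomorphism.

(3) Every module in $\cO_k$ is completely reducible.

(4) $L(k\Lambda_0)$ is a direct summand of every module in $\cO_k$ which
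contains it.
\end{theorem}

\pf By Theorem \ref{known}, (1) implies (2). It is clear that (2) implies
(3) and that (3) implies (4). A proper essential extension does not split,
so (4) implies (1) by Lemma \ref{lvac}. \qed

\medskip
For example, let $\g=D_4$ and $k=-2$. Then $\beta_k=\al_0$ and $m_k=-1$. The
proof gives a highest weight $L_{-2}(D_4)$-module with highest weight
$-2\Lambda_0+\al_0$ which contains the vacuum module as a proper submodule.

\section{$g$-rationality}

In this section $k\ne-\cox^\vee$ and $g$ is an inner automorphism of $\g$
of finite order $T$. We use the same letter for the induced automorphism of
$L_k(\g)$. We refer to \cite{DLM2} for weak $g$-twisted modules. Such a
module is {\em admissible} if it has a grading
$M=\bigoplus_{n\in\frac1T\Z_+}M(n)$ in which $v_m$ has degree $\wt v-m-1$
for each homogeneous $v$. (This use of the word is unrelated to admissible
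levels.) A vertex operator algebra is {\em $g$-rational} if all its
admissible $g$-twisted modules are completely reducible.

Conjugating $g$ does not affect $g$-rationality. So we can assume that
$g=\exp(-2\pi i\,\ad\xi)$ with $\xi\in\h$ in the closed fundamental alcove.
Put $d=D+\xi$. Then $\al_i(d)\in\frac1T\Z_+$ for $0\le i\le l$. Let
$$J=\{j\mid\al_j(d)=0\},\qquad \gh'=\fu_-\oplus\fl\oplus\fu_+,$$
where the three summands correspond to the negative, zero and positive
eigenvalues of $\ad d$. The Lie algebra $\fl$ is finite dimensional and
reductive, with Cartan subalgebra $\hh'$ and simple roots $\al_j$ for
$j\in J$. Restriction to $\h$ identifies its roots with those of the fixed
point subalgebra $\g^g$.

We say that a weak $L_k(\g)$-module is {\em $d$-graded} if it has a grading
by $\frac1T\Z_+$ in which an eigenvector of $\ad d$ in $\gh'$ with
eigenvalue $s$ acts with degree $-s$.

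\begin{lem}\label{lli}
The category of admissible $g$-twisted $L_k(\g)$-modules is isomorphic to
the category of $d$-graded weak $L_k(\g)$-modules.
\end{lem}

\pf Set
$$\Phi(z)=z^{-\xi(0)}\exp\Big(\sum_{n\ge1}\frac{\xi(n)}{n}(-z)^{-n}\Big).$$
By \cite{L}, replacing $Y_M(v,z)$ by $Y_M(\Phi(z)v,z)$ is an isomorphism
from the category of weak modules to that of weak $g$-twisted modules. For
a root vector $u\in\g_\al$ the operator $u(n)$ becomes the twisted mode
$u_{n+\al(\xi)}$, and the modes of $\h$ change only by scalars. So the two
conditions on the grading agree for the modes of $\g$. This is enough since
$\g$ generates $L_k(\g)$. \qed

\medskip
To prove complete reducibility we need to extend Theorem \ref{known} (3) to
modules on which $\h$ is not assumed to be diagonalizable (cf. \cite{GK}).

\begin{lem}\label{lss}
Let $k$ be admissible and let $M\in\cE_k$ with $D$ diagonalizable. Then $M$
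is a direct sum of irreducible highest weight modules.
\end{lem}

\pf By Lemma \ref{lflag} we can assume that $M$ has a highest weight flag.
Its quotients are irreducible by Theorem \ref{known} (3), so $M$ has finite
length. It is then enough to split each subquotient
$$0\to L(\mu)\to N\to L(\la)\to0$$
of length two. For $h\in\hh$ the endomorphism $\nu_N(h)$ vanishes on
$L(\mu)$ and has image in $L(\mu)$. So it is zero if $\la\ne\mu$. Let
$\la=\mu$. Since $\la\in\Adm_k$ is regular dominant, Lemma \ref{lself} gives
$\nu_N(\gamma^\vee)=0$ for all $\gamma\in\Pi(\la)$. These coroots span
$\hh'$ because $\Delta(\la)$ is conjugate to $\Delta(k\Lambda_0)$. Also
$\nu_N(D)=0$. In both cases $N$ lies in $\cO_k$, and it splits by Theorem
\ref{known} (3). \qed

\begin{lem}\label{lfin}
Let $k$ be admissible and assume that $\al_j\in\Delta(\la)$ for all $j\in J$
and all $\la\in\Adm_k$. Then every $d$-graded weak $L_k(\g)$-module is
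completely reducible.
\end{lem}

\pf Let $B=U(\fl)/(K-k)$. For a $B$-module $F$, on which we let $\fu_+$ act
as zero, denote by $\bar M(F)$ the quotient of
$U(\gh')\otimes_{U(\fl\oplus\fu_+)}F$ by the span of the vectors $a_nw$ with
$a\in N_k$. This is a $d$-graded weak $L_k(\g)$-module. Each homogeneous
subspace of $\bar M(B)$ is a $B$-bimodule, and
$$\bar M(F)=\bar M(B)\otimes_BF.$$
(This is the affine case of the construction of Verma type twisted modules
from bimodules in \cite{DJ}.) In particular $\bar M(B)(0)=B/I$ for a
two-sided ideal $I$, and $\bar M(F)(0)=F/IF$. Put $A=B/I$. By the universal
property of $\bar M(F)$, the ideal $I$ annihilates the vectors killed by
$\fu_+$ in any weak $L_k(\g)$-module.

We claim that $A$ is finite dimensional. By Duflo's theorem \cite{Du}, every
primitive ideal of $A$ is the annihilator of an irreducible highest weight
$\fl$-module $F$. Since $IF=0$, the module $\bar M(F)$ is nonzero. Letting
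$-d$ act as the degree operator makes it a highest weight $\gh$-module. Its
highest weight $\la$ lies in $\Adm_k$ by Theorem \ref{known} (2). As $\la$
is regular dominant, the assumption gives
$\langle\la,\al_j^\vee\rangle\in\Z_+$ for $j\in J$. Hence $F$ is finite
dimensional. By Theorem \ref{known} (1) there are finitely many such $F$. So
the Jacobson radical $R$ of $A$ has finite codimension. The algebra $A$ is
noetherian and each of its prime ideals is an intersection of primitive
ideals \cite[Chapter 3]{Di}. Thus $R$ is nilpotent. Each $R^n/R^{n+1}$ is a
finitely generated $A/R$-module, and the claim follows.

Now let $M$ be a $d$-graded weak $L_k(\g)$-module, and let $M_n$ be the
submodule generated by the $M(s)$ with $s\le n$. The quotient
$M_n/M_{n-1/T}$ is generated by the image of $M(n)$. This image is killed by
$\fu_+$ and is therefore an $A$-module. Since $\fl$ acts locally finitely on
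$A$-modules and on $\gh'$, it acts locally finitely on $M_n/M_{n-1/T}$. Local
finiteness is preserved by extensions because $U(\fl)$ is noetherian. So
$\fl$ acts locally finitely on $M$.

Let $\xi_s$ be the semisimple part of $\xi$ on $M$ and let $D$ act on $M(n)$
as $-n-\xi_s$. This makes $M$ a $\gh$-module on which $D$ is diagonalizable,
and its $\gh$-submodules are exactly its graded $\gh'$-submodules. For
homogeneous $w\in M$ the space $U(\fu_+)U(\fl)w$ is stable under $\bh$. It
is finite dimensional, since the homogeneous subspaces of $U(\fu_+)$ are
finite dimensional and the grading of $M$ is bounded below. Thus
$M\in\cE_k$, and Lemma \ref{lss} finishes the proof. \qed

\medskip
The second main theorem is the following classification.

\begin{theorem}\label{main2}
Let $k\ne-\cox^\vee$ and let $g$ be an inner automorphism of $\g$ of finite
order. Then $L_k(\g)$ is $g$-rational if and only if $k$ is admissible and,
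with $q$ the denominator of $k$, one of the following holds:

(1) $q=1$;

(2) $\g^g$ is abelian;

(3) $q=r>1$ and every root of $\g^g$ is a short root of $\g$.
\end{theorem}

\pf By Lemma \ref{lli} we can work with $d$-graded modules. Suppose that $k$
is not admissible and let $E$ be the extension in Lemma \ref{lvac}. The
eigenvalues of $d$ on $E$ lie in $\frac1T\Z$ and are bounded above, say by
the integer $n_0$. So $E$ is $d$-graded by the eigenvalues of $n_0-d$. By
Remark \ref{rD}, $L(k\Lambda_0)$ has no $\gh'$-stable complement in $E$.
Thus $L_k(\g)$ is not $g$-rational.

From now on let $k$ be admissible. By (\ref{eint}), all long real roots lie
in $\Delta(k\Lambda_0)$ if and only if $q=1$. If $r>1$, all short real roots
do so if and only if $q\mid r$. The lengths of the roots of $\g^g$ are those
of the $\al_j$ with $j\in J$. Hence one of (1)-(3) holds if and only if
\begin{equation}\label{econd}
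\widetilde W\al_j\subset\Delta(k\Lambda_0)\qquad\text{for all }j\in J.
\end{equation}
If (\ref{econd}) holds, then $\al_j\in\Delta(\la)$ for all $j\in J$ and
$\la\in\Adm_k$ by the definition of $\Adm_k$. So $L_k(\g)$ is $g$-rational
by Lemma \ref{lfin}.

Finally suppose that $\al_j\notin y\Delta(k\Lambda_0)$ for some $j\in J$ and
$y\in\widetilde W$. We claim that $y\Delta(k\Lambda_0)=\Delta(\la)$ for some
$\la\in\Adm_k$. If $y$ permutes the simple roots we can take
$\la=y\circ k\Lambda_0$. Assume that $\la$ works for $y$, and let $\al$ be a
simple root. If $\al\in\Delta(\la)$ then $s_\al\Delta(\la)=\Delta(\la)$ and
$\la$ works for $s_\al y$. If $\al\notin\Delta(\la)$ then $s_\al\circ\la$ is
again regular dominant and works for $s_\al y$. This proves the claim.

For this $\la$ the module $L(\la)$ lies in $\cO_k$, and $f=f_j$ is injective
on it by Lemma \ref{linj}. By Proposition \ref{ploc}, $L(\la)_f$ is a weak
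$L_k(\g)$-module. Since $[d,f]=0$, it is $d$-graded by the eigenvalues of
$\la(d)-d$. It contains $L(\la)$ properly as it has the weight $\la+\al_j$,
and each of its nonzero submodules meets $L(\la)$. So it is not completely
reducible and $L_k(\g)$ is not $g$-rational. \qed

\medskip
Case (3) occurs, for instance, for $L_{-1/2}({\mathfrak{sp}}_{2l})$ with
$l\ge2$ and the involution whose fixed point subalgebra is
${\mathfrak{gl}}_l$.

If $\g$ has type $A_1$, $B_l$, $C_l$, $E_7$, $E_8$, $F_4$ or $G_2$, every
automorphism of $L_k(\g)$ is inner, and Theorem \ref{main2} settles
$g$-rationality for all $g$ of finite order. Our proof does not cover outer
automorphisms in the remaining types, because the vacuum module then no
longer provides a twisted module to start from.

\end{document}
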